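\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,bm}
\newtheorem{theorem}{Theorem}
\renewcommand{\vec}[1]{\bm{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\GVF}{\mathrm{GVF}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dee}{\mathrm d}
\newcommand{\alg}{^{\mathrm{alg}}}

\begin{document}
\title{Globally Valued Fields and Companionability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C10, 03C60, 03C66, 12H05, 14G17, 14G40}

\begin{abstract}
The theory of globally valued fields with no archimedean part has a
model-companion.  This is the function-field case of a conjecture of
Ben Yaacov and Hrushovski, and it covers all globally valued fields of
positive characteristic.  An obstruction to solving a system of
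conditions on heights may have any degree, and so might be lost in an
ultraproduct; but in characteristic $p$, by means of commuting
derivations and $p$-th roots, the degree can be bounded in advance.
The bound does not depend on $p$, and it carries over to characteristic
zero.  The number-field case is not settled here.  Finally, the
completions of the model-companion are determined by the
characteristic.  Hence the theory of the algebraic closure of
$\Bbbk(t)$, with its heights, is model-complete and depends only on the
characteristic of~$\Bbbk$.
\end{abstract}

\maketitle

An \textbf{absolute value} on a field $K$ will always be real-valued,
non-archimedean, and trivial on the prime field.  Let $V(K)$ be the set
of these, the trivial one included.  By a \textbf{tuple} we mean a
finite tuple with some nonzero entry.  A tuple $\vec a$ in $K$
determines a function $[\vec a]$ on $V(K)$, where
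\begin{equation*}
[\vec a](v)=\log\max_j|a_j|_v.
\end{equation*}
If $\vec a\otimes\vec b$ is the tuple of all products $a_jb_l$, then
$[\vec a\otimes\vec b]=[\vec a]+[\vec b]$.  Let $\Div(K)$ be the
$\Q$-span of these functions, ordered pointwise; each of its elements
has the form $([\vec a]-[\vec b])/k$.  Absolute values extend to all
larger fields; so if $K\subseteq L$, then $\Div(K)$ is an ordered
subspace of $\Div(L)$.  A \textbf{globally valued field,} or GVF, is a
field $K$ with a $\Q$-linear map $\ell$ from $\Div(K)$ to $\R$ such that
\begin{align*}
D\geq0&\implies\ell(D)\geq0,&
a\in K^\times&\implies\ell([a])=0.
\end{align*}
The second condition is the product formula.  The \textbf{height} of
$\vec a$ is $\ell([\vec a])$, denoted by $h(\vec a)$.  It is
non-negative, and it is unchanged when $\vec a$ is scaled.  The basic
example is $\Bbbk(t)\alg$, for any field $\Bbbk$, with the usual Weil
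height.

These structures were introduced by Ben Yaacov and Hrushovski
\cite{BH}.  The general notion, for which see \cite{BDHS}, allows also
archimedean absolute values, as on a number field.  Our GVFs are those
whose archimedean error is $0$, and they include all those of positive
characteristic.  They are the models of a universal theory, which we
call $\GVF$, in the unbounded continuous logic of \cite{BY}.  The
signature is that of fields, with a predicate for height in each finite
number of arguments.

Ben Yaacov and Hrushovski have conjectured that the theory of globally
valued fields has a model-companion (see \cite{BH,BDHS}).  Using the
description in \cite{BDPP} of the cone of movable curves, they proved
that $\Bbbk(t)\alg$ is existentially closed \cite{BH}.  Szachniewicz
proved the same for $\Q\alg$ \cite{Sz}.  Destic, Hultberg, and
Szachniewicz proved that heights of cycles vary continuously in flat
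families over a GVF \cite{DHS}.  These results leave open whether even
an ultrapower of $\Bbbk(t)\alg$ is existentially closed.  We shall show
(as Theorem~\ref{thm:main} below) that $\GVF$ has a model-companion.
We know of no earlier proof in any characteristic.  The conjecture for
fields with an archimedean part is not proved here.

Two notions of the logic will be needed.  The \textbf{ultraproduct} of
GVFs $K_i$ consists of those elements $(a_i)$ of the field-theoretic
ultraproduct for which $\lim h(1,a_i)<\infty$; and its heights are given
by $h(\vec a)=\lim h(\vec a_i)$.  Limits, and the words `almost all',
refer to the ultrafilter.  If the $K_i$ are algebraically closed, so is
their ultraproduct.  Next, $K$ is \textbf{existentially closed in} an
extension $L$, provided that, whenever finitely many polynomial
equations and inequations over $K$ have a solution in $L$, they have a
solution in $K$ at which finitely many given tuples of polynomials have
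heights as near as we like to their heights at the first solution.  If
this is so for all $L$, then $K$ is \textbf{existentially closed.}

Being universal, $\GVF$ is companionable just in case its existentially
closed models compose an elementary class, and this means that the class
is closed under ultraproducts and ultraroots \cite{ES,BBHU,BY}.
Ultraroots cause no trouble: if $K\subseteq L$, and an ultrapower of $K$
is existentially closed in the corresponding ultrapower of $L$, then $K$
is existentially closed in $L$.  So the question is only about
ultraproducts.

The same question arises in the work of Kasal and Pierce on chains of
theories \cite{KP}.  They show that companionability passes to the union
of a chain when the model-companions form a chain too, and they show what
can go wrong otherwise.  In a differential field of characteristic $p$,
the only obstruction to adjoining a $p$-th root of an element is a
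nonzero derivative.  With finitely many commuting derivations, one
formula detects this.  With infinitely many, there are existentially
closed models in which the obstruction comes later and later in the
chain, and then their ultraproduct has neither an obstruction nor a root
\cite[Thm~3]{KP}.

The same thing threatens to happen for $\GVF$.  Here too, a system is
soluble unless there is an obstruction, and the obstruction has a degree
with no evident bound.  We shall show that it cannot be postponed in
this way.  For this we use a standard fact resembling the observation just
made: a function field has a finite basis of commuting derivations, and
whatever they all annihilate is a $p$-th power.  This will let us extract
roots of obstructions.

We first say what the obstructions are.  The duality between extensions
of $\ell$ and effective divisors underlies also \cite{BH} and \cite{Sz}.

\begin{theorem}\label{thm:dual}
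Suppose $K$ is a GVF, and $\vec c_0$, \dots, $\vec c_r$ are tuples, each
with $1$ as an entry, in a field $F$ that is algebraic over
$K(\vec c_0)$.  Let $\gamma_s\in\R$ and $\epsilon>0$.  If $F$ cannot be
made into a GVF extending $K$ in which
$|h(\vec c_s)-\gamma_s|\leq\epsilon$ for each $s$, then there are $f$ in
$F^\times$, a positive integer $k$, an element $E$ of $\Div(K)$, and
rational numbers $\theta_s$ such that
\begin{align}\label{eqn:obs}
\frac1k[f]+E&\leq\sum_s\theta_s[\vec c_s],&
\ell(E)&>\sum_s\theta_s\gamma_s+\epsilon\sum_s|\theta_s|.
\end{align}
\end{theorem}

\begin{proof}
The functions $[f]/k$ compose a subspace of $\Div(F)$.  For $D$ in
$\Div(F)$, let
\begin{equation*}
\pi(D)=\inf\Bigl\{\sum_s\theta_s\gamma_s+\epsilon\sum_s|\theta_s|-\ell(E)
\colon D+\frac1k[f]+E\leq\sum_s\theta_s[\vec c_s]\Bigr\}.
\end{equation*}
The set here is not empty.  For, $D\leq([\vec a]-[b])/k$ for some
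$\vec a$, $b$, and $k$.  Also $[\vec a]\leq[\vec a']$, where $\vec a'$
lists the coefficients of the minimal polynomials of the $a_j$ over
$K(\vec c_0)$.  The entries of $\vec a'$ are quotients
$P_j(\vec c_0)/Q(\vec c_0)$ of polynomials over $K$; and if $\vec e$
lists the coefficients of the $P_j$, then for large $n$,
\begin{equation*}
[\vec a']\leq[\vec e]+n[\vec c_0]-[Q(\vec c_0)].
\end{equation*}

Suppose \eqref{eqn:obs} has no solution.  Then $\pi(0)=0$.  Since $\pi$
is subadditive and positively homogeneous, it is therefore real-valued,
and by the Hahn--Banach Theorem it dominates a $\Q$-linear map $\ell'$.
We have $\pi(D)\leq0$ when $D\leq0$, and also
\begin{align*}
\pi(\pm[f])&\leq0,&
\pi(\pm E)&\leq\pm\ell(E),&
\pi(\pm[\vec c_s])&\leq\pm\gamma_s+\epsilon.
\end{align*}
So $\ell'$ makes $F$ into a GVF of the kind required.
\end{proof}

We call a solution of \eqref{eqn:obs} an \textbf{obstruction,} and $k$
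its \textbf{degree.}  For example, let $F=K\alg$, with $r=0$ and
$\vec c_0=(1)$ and $\gamma_0=0$.  If $[f]+kE\leq0$, then the same holds
for each conjugate of $f$; by taking the norm, we obtain $\ell(E)\leq0$.
Thus there is no obstruction.  So every GVF extends to its algebraic
closure, and existentially closed GVFs are algebraically closed.

An inequality between divisors is witnessed by finitely many equations.
Indeed, $[\vec a]\leq[\vec b]$ if and only if each $a_j$ satisfies an
equation
\begin{equation}\label{eqn:int}
X^n+Q_1(\vec b)X^{n-1}+\dots+Q_n(\vec b)=0,
\end{equation}
where $Q_s$ is a form of degree $s$ over the prime field $\Bbbk$.
Sufficiency is clear.  For necessity, let $z$ be an indeterminate.  Then
$za_j$ lies in every discrete valuation ring of
$\Bbbk(z,\vec a,\vec b)$ that includes $\Bbbk[z\vec b]$, and so it is
integral over this graded ring.

Suppose $K$ is an algebraically closed subfield of the ultraproduct of
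algebraically closed GVFs $K_i$.  Then a finitely generated field
extension $F$ of $K$ can be \textbf{spread out.}  That is, we present $F$
by generators of a prime ideal in a polynomial ring over $K$.  For almost
all $i$, the components of these generators generate a prime ideal over
$K_i$, and this presents a field $F_i$.  Now $F$ embeds in the
field-theoretic ultraproduct of the $F_i$, and it is linearly disjoint
over $K$ from that of the $K_i$.  Thus an element $b$ of $F$ has
components $b_i$.  A given equation, inequation, or linear independence
over the ground field holds of the components for almost all $i$; and
the transcendence degree is preserved, as is the degree over a given
subfield $K(\vec x)$.  For these standard facts, see \cite{DS}.  By
\eqref{eqn:int}, a given inequality in $\Div(F)$ is preserved too.

We now introduce a quantity that, unlike the existence of an
obstruction, will be visible in ultraproducts.  Let $K$ be algebraically
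closed, and let
\begin{align*}
F&=K(\vec a),&\vec a&=(a_0,\dots,a_N),&a_0&=1.
\end{align*}
Let $I_n$ be the space of forms of degree $n$ in $K[Y_0,\dots,Y_N]$ that
vanish at $\vec a$, and let $\omega_n$ be the exterior product of a basis
of $I_n$.  We identify forms, and their exterior products, with their
lists of coordinates with respect to the monomials, and we let
$\|\cdot\|_v$ be the greatest absolute value of a coordinate.  For every
form $P$ of degree $n$,
\begin{equation}\label{eqn:dist}
\frac{\|\omega_n\wedge P\|_v}{\|\omega_n\|_v}=\min_{Q\in I_n}\|P-Q\|_v.
\end{equation}
Indeed, by pivoting on a largest coordinate of $\omega_n$, we obtain a
basis of $I_n$ in reduced echelon form whose entries have absolute value
at most $1$.  When we use this basis to clear the pivot coordinates of
$P$, the norm of what remains is equal to each side of
\eqref{eqn:dist}.

If $K$ is a GVF and $\vec u$ is a tuple in $F$, we define
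\begin{equation*}
\lambda_n(\vec u)=\inf\Bigl(h\bigl((\omega_n\wedge P_l)_l\bigr)-h(\omega_n)\Bigr).
\end{equation*}
The infimum is over all families of forms $P_l$ of degree $n$ over $K$
such that, for some $g$ in $F^\times$, we have $P_l(\vec a)=gu_l$ for
each $l$; it is $\infty$ if there is no such family.  Only the heights
of $K$ are involved here, and $F$ need not be a GVF.

\begin{theorem}\label{thm:min}
In the foregoing notation:
\begin{enumerate}
\item If $F$ is a GVF extending $K$, then
$h(\vec u)\leq n\,h(\vec a)+\lambda_n(\vec u)$.
\item If $K$ is existentially closed in an ultraproduct $K^*$ of
algebraically closed GVFs $K_i$, and $F$ is spread out, then
$\lambda_n(\vec u)\leq\lim\lambda_n(\vec u_i)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\omega$ for $\omega_n$.  If $P_l(\vec a)=gu_l$ for each $l$, then
by \eqref{eqn:dist},
\begin{equation*}
[g]+[\vec u]\leq n[\vec a]+[(\omega\wedge P_l)_l]-[\omega]
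\end{equation*}
on $V(F)$.  Applying $\ell$, we obtain the first claim.

For the second, suppose $\lim\lambda_n(\vec u_i)<\rho<\infty$.  Choose a
set $S$ of monomials that is a basis for the forms of degree $n$ modulo
$I_n$.  For almost all $i$, it is a basis modulo the corresponding space
over $K_i$, and $\omega_i$ is the exterior product of a basis of that
space.  So there are forms $P_{li}$ in the span of $S$ that witness
$\lambda_n(\vec u_i)<\rho$.  By scaling, we may assume that one of their
coefficients is $1$.  Each coefficient of $P_{li}$, multiplied by a fixed
nonzero coordinate of $\omega_i$, appears up to sign among the
coordinates of $\omega_i\wedge P_{li}$.  Hence the tuple of all
coefficients of the $P_{li}$ has height less than $\rho+h(\omega_i)$.
This is bounded, and so the $P_{li}$ are the components of forms $P_l$
over $K^*$.

These forms are in the span of $S$, they are not all $0$, and
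\begin{equation*}
h\bigl((\omega\wedge P_l)_l\bigr)-h(\omega)\leq\rho.
\end{equation*}
By linear disjointness, their coefficients satisfy the linear equations
over $K$ which express that $P_l(\vec a)u_{l'}=P_{l'}(\vec a)u_l$ for all
$l$ and $l'$.  Since $K$ is existentially closed in $K^*$, there are
such forms over $K$, with $\rho$ increased as little as we like.  For
these, $(P_l(\vec a))_l$ is a nonzero multiple of $\vec u$.  Thus
$\lambda_n(\vec u)\leq\rho$.
\end{proof}

Our bounds will be expressed in terms of some auxiliary data, which can
be chosen in any characteristic.  Let $F$ have transcendence degree $d$
over $K$.  With new indeterminates $z$ and $t_{\mu j}$, where
$0\leq\mu\leq d$ and $0\leq j\leq N$, we let
\begin{align*}
y_j&=za_j,&L&=K(\vec y)=F(z),&x_\mu&=\sum_jt_{\mu j}y_j.
\end{align*}
Choose from among the $y_j$ a separating transcendence basis
$(\xi_0,\dots,\xi_d)$ of $L$ over $K$.  Over $K(\vec t)$ we have
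\begin{equation*}
\dee x_0\wedge\dots\wedge\dee x_d=J\,\dee\xi_0\wedge\dots\wedge\dee\xi_d
\end{equation*}
for some $J$ in $L[\vec t]$.  Here $J\neq0$, since $\vec t$ can be
specialized so that $\vec x=\vec\xi$.  Thus $L(\vec t)$ is a finite
separable extension of $K(\vec t,\vec x)$.  Choose a basis $(\beta_j)$ of
this extension consisting of monomials in $\vec y$, and let $(\beta_j^*)$
be the dual basis with respect to the trace.  Choose a nonzero $\Delta$
such that all of
\begin{equation*}
\Delta,\qquad\Delta J,\qquad\Delta\beta_j^*
\end{equation*}
are in $K[\vec t,\vec y]$, and choose polynomials in $K[\vec t,\vec Y]$
that represent them.  Let $c_0$ bound the degrees in $\vec Y$ of these
polynomials and of the monomials $\beta_j$.  Let $\vec e$ list $1$ and
the coefficients of the polynomials.  We call all of these choices a
\textbf{frame} for $\vec a$, and its \textbf{constants} are
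\begin{align*}
c&=d+1+3c_0,&C&=[\vec e].
\end{align*}
Now $J$ is computed from one separable equation over $K(\vec\xi)$ for
each $y_j$, and traces are computed from the multiplication table of the
$\beta_j$.  Therefore, when $F$ is spread out, a frame yields frames for
almost all $\vec a_i$, with the same $c$, and with
$\lim\ell(C_i)=\ell(C)$.

Suppose $M$ is a finitely generated extension of a perfect field of
characteristic $p$, with a separating transcendence basis
$(x_0,\dots,x_d)$, and let $q$ be a positive power of $p$.  Each $r$ in
$M$ is uniquely a sum $\sum_\alpha r_\alpha{}^q\vec x^\alpha$, where
$0\leq\alpha_\mu<q$.  We define
\begin{equation*}
\kappa_{\vec x}(r)=r_{(q-1,\dots,q-1)}.
\end{equation*}
Then $\kappa_{\vec x}$ is additive, and
$\kappa_{\vec x}(s^qr)=s\kappa_{\vec x}(r)$.  This is the extraction of
roots mentioned earlier.  If $q=p$, and $\partial_\mu$ is
$\partial/\partial x_\mu$, then $\kappa_{\vec x}(r)$ is, up to sign, the
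$p$-th root of $\partial_0{}^{p-1}\dotsm\partial_d{}^{p-1}r$, an element
that every $\partial_\mu$ annihilates; and for larger $q$ we iterate.
By a theorem of Cartier (see \cite[\S1.3]{BK}), the map
$r\,\dee\vec x\mapsto\kappa_{\vec x}(r)\,\dee\vec x$ on differential
forms of top degree is independent of $\vec x$.  Equivalently, if
$\dee\vec x=J\,\dee\vec\xi$, then
\begin{equation}\label{eqn:cartier}
\kappa_{\vec\xi}(r)=\kappa_{\vec x}(rJ^{q-1}).
\end{equation}

The use of this map to obtain sections of a fixed twist of a
pseudo-effective line bundle is familiar in birational geometry, as for
example in \cite{Mu}; and our $\Delta$ plays the part of a test element
of Hochster and Huneke \cite[\S6]{HH}.  What we need in addition is an
estimate at all absolute values of $K$ at once, whose error is a single
element of $\Div(K)$.

\begin{theorem}\label{thm:root}
Suppose $K$ is algebraically closed of characteristic $p$, and $\vec a$
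has a frame with constants $c$ and $C$.  Let $q$ be a positive power of
$p$, and $n$ a positive integer, and suppose
\begin{equation}\label{eqn:hyp}
[f]+q[\vec u]+qE\leq qn[\vec a],
\end{equation}
where $f\in F^\times$, and $\vec u$ is a tuple in $F$, and
$E\in\Div(K)$.  Then there are $g$ in $F^\times$ and forms $P_l$ of
degree $n+c$ over $K$ such that $P_l(\vec a)=gu_l$ for each $l$, and
\begin{equation*}
[(\omega_{n+c}\wedge P_l)_l]-[\omega_{n+c}]\leq2C-E.
\end{equation*}
\end{theorem}

\begin{proof}
Let $K'$ be the perfect closure of $K(\vec t)$, and let $L'=LK'$.  Then
$L'$ includes $L\otimes_KK'$, and $(\beta_j)$ and $(\beta_j^*)$ are still
dual bases of $L'$ over $K'(\vec x)$.  For $v$ in $V(K)$, let $v'$ be the
extension to $K'$ of the Gauss absolute value on $K(\vec t)$.

We show first that, if $w$ is in $V(L')$ and extends $v'$, then
\begin{equation}\label{eqn:max}
\max_\mu|x_\mu|_w=\max_j|y_j|_w.
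\end{equation}
Consider the residues of those forms in $I_m$ whose norm at $v$ is at
most $1$.  By the echelon basis used for \eqref{eqn:dist}, these compose
a space of the same dimension as $I_m$.  As $m$ varies, we obtain a
homogeneous ideal over the residue field of $v$, with the same Hilbert
function as $\bigoplus_mI_m$.  It therefore defines a projective scheme
of dimension $d$.  The residues of the $t_{\mu j}$ are algebraically
independent over that field, so the $d+1$ linear forms having them as
coefficients have no common zero on the scheme.  But if $|y_j|_w$ is
greatest when $j=j_0$, then the residue of $\vec y/y_{j_0}$ is a point of
the scheme.  Hence $|x_\mu|_w=|y_{j_0}|_w$ for some $\mu$.  Since
$|x_\mu|_w\leq|y_{j_0}|_w$ for every $\mu$, we have \eqref{eqn:max}.

Now we extract the root.  Let $f'=fz^{qn}$.  Some coefficient in the
expansion of $f'$ with respect to $\vec\xi$ is not $0$, and so there is
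an exponent $\gamma$, with $0\leq\gamma_\mu<q$, such that the element
\begin{equation*}
g_0=\kappa_{\vec\xi}(f'\vec\xi^\gamma)
\end{equation*}
of $L$ is not $0$.  Since $\Tr(s^q)=\Tr(s)^q$, the $q$-th powers of the
$\beta_j$ and the $\beta_j^*$ are again dual bases.  Thus, for $r$ in
$L'$,
\begin{align*}
r&=\sum_j\Tr\bigl(r(\beta_j^*)^q\bigr)\beta_j{}^q,&
\kappa_{\vec x}(r)&=\sum_j\kappa_{\vec x}\Bigl(\Tr\bigl(r(\beta_j^*)^q\bigr)\Bigr)\beta_j.
\end{align*}
Combining this with \eqref{eqn:cartier}, we obtain
\begin{equation}\label{eqn:root}
\Delta^2g_0u_l
=\kappa_{\vec x}\bigl(\Delta^{2q}J^{q-1}f'u_l{}^q\vec\xi^\gamma\bigr)
=\sum_j\kappa_{\vec x}(\Tr r_{jl})\,\beta_j,
\end{equation}
where
\begin{equation*}
r_{jl}=f'u_l{}^q\cdot\vec\xi^\gamma\cdot
\Delta\,(\Delta J)^{q-1}(\Delta\beta_j^*)^q.
\end{equation*}
Let $n'=n+d+1+2c_0$.  Suppose $w$ extends $v'$.  By \eqref{eqn:hyp},
\begin{equation*}
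|f'u_l{}^q|_w\leq\exp(-qE(v))\max_j|y_j|_w{}^{qn}.
\end{equation*}
The last part of $r_{jl}$ is a product of $2q$ of the polynomials of the
frame.  Therefore, by \eqref{eqn:max},
\begin{equation}\label{eqn:est}
|r_{jl}|_w\leq\exp\bigl(q(2C(v)-E(v))\bigr)
\max(1,|x_0|_w,\dots,|x_d|_w)^{qn'}.
\end{equation}

At an absolute value of $K'(\vec x)$, the trace of $r_{jl}$ is bounded by
the greatest of the $|r_{jl}|_w$, where $w$ ranges over the extensions to
$L'$.  We use this three times.  First let $v$ be trivial, so that
$C(v)=E(v)=0$.  By considering the absolute values that come from the
irreducible polynomials of $K'[\vec x]$, we see that $\Tr r_{jl}$ is in
$K'[\vec x]$.  By considering the one that comes from the total degree,
we see that this polynomial has degree at most $qn'$.  Then, for
arbitrary $v$, by considering the Gauss extension of $v'$, we see that
\begin{equation*}
\|\Tr r_{jl}\|_{v'}\leq\exp\bigl(q(2C(v)-E(v))\bigr).
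\end{equation*}
Now $\kappa_{\vec x}(\Tr r_{jl})$ is a polynomial of degree at most $n'$,
whose coefficients are $q$-th roots of coefficients of $\Tr r_{jl}$.
Substituting $\sum_jt_{\mu j}Y_j$ for $x_\mu$ does not increase norms at
$v'$.  So \eqref{eqn:root} gives polynomials $P'_l$ in $K'[\vec Y]$, of
degree at most $n+c$, such that, for all $v$,
\begin{align}\label{eqn:P'}
P'_l(\vec y)&=\Delta^2g_0u_l,&
\|P'_l\|_{v'}&\leq\exp(2C(v)-E(v)).
\end{align}

It remains to remove $z$ and $\vec t$.  Fix a basis of $K'$ over $K$ that
contains the monomials in $\vec t$.  The element $\Delta^2g_0$ is in
$L[\vec t]$.  It is also in $(F\otimes_KK')[z]$, by \eqref{eqn:P'}, since
some $u_l$ is not $0$.  Hence it is a nonzero element of $F[z,\vec t]$.
Choose $\nu$ so that the coefficient $G$ of $z^\nu$ in it is not $0$.
Let $P''_l$ be the homogeneous part of $P'_l$ of degree $\nu$, multiplied
by $Y_0{}^{n+c-\nu}$.  Then $P''_l$ is a form of degree $n+c$, it obeys
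the bound in \eqref{eqn:P'}, and $P''_l(\vec a)=Gu_l$.

Write $G=\sum_\alpha G_\alpha\vec t^\alpha$, where $G_\alpha\in F$, and
expand the coefficients of $P''_l$ in our basis of $K'$.  We find forms
$P_{l\alpha}$ over $K$ such that $P_{l\alpha}(\vec a)=G_\alpha u_l$,
while $P''_l-\sum_\alpha\vec t^\alpha P_{l\alpha}$ is in the span of
$I_{n+c}$.  Writing $\omega$ for $\omega_{n+c}$, we then have
$\omega\wedge P''_l=\sum_\alpha\vec t^\alpha(\omega\wedge P_{l\alpha})$,
and so
\begin{equation*}
\|\omega\wedge P_{l\alpha}\|_v\leq\|\omega\wedge P''_l\|_{v'}
\leq\|\omega\|_v\exp(2C(v)-E(v)).
\end{equation*}
We choose $\alpha$ so that $G_\alpha\neq0$, and we let $g=G_\alpha$ and
$P_l=P_{l\alpha}$.
\end{proof}

In the foregoing, the constants depend neither on $q$ nor on $f$.  We
can therefore remove all reference to the degree of an obstruction, and
even to the characteristic.  Let us call a GVF \textbf{admissible} if it
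is algebraically closed, and either it has positive characteristic, or
it is existentially closed in some ultraproduct of algebraically closed
GVFs of positive characteristic.  We write $\vec b^m$ for the tuple of
$m$-th powers of the entries of $\vec b$, so that
$[\vec b^m]=m[\vec b]$.

\begin{theorem}\label{thm:bound}
Suppose $K$ is admissible, and $\vec a$ has a frame with constants $c$
and $C$.  If, for some positive integer $k$,
\begin{equation}\label{eqn:k}
[f]+k[\vec b]+kE\leq k[\vec a],
\end{equation}
where $f\in F^\times$, and $\vec b$ is a tuple in $F$, and
$E\in\Div(K)$, then for every positive integer $m$,
\begin{equation*}
\lambda_{m+1+c}(\vec b^m)\leq2\ell(C)-m\,\ell(E).
\end{equation*}
\end{theorem}

\begin{proof}
Suppose first $K$ has characteristic $p$.  Let $q$ be a power of $p$
that exceeds $k$, and let $j$ be least such that $jk\geq qm$; then
$jk<q(m+1)$.  Let $b$ be a nonzero entry of $\vec b$.  Since
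$[b]\leq[\vec b]$ and $[\vec a]\geq0$, we have by \eqref{eqn:k}
\begin{equation*}
[f^jb^{jk-qm}]+q[\vec b^m]+jkE\leq jk[\vec a]\leq q(m+1)[\vec a].
\end{equation*}
By Theorem~\ref{thm:root} then,
\begin{equation*}
\lambda_{m+1+c}(\vec b^m)\leq2\ell(C)-\frac{jk}q\,\ell(E).
\end{equation*}
As $q$ grows, $jk/q$ tends to $m$.

In the other case, $K$ is existentially closed in an ultraproduct of
algebraically closed GVFs $K_i$ of positive characteristic.  We spread
out $F$, the frame, and the inequality \eqref{eqn:k}.  By the first
case, for almost all $i$,
\begin{equation*}
\lambda_{m+1+c}(\vec b_i{}^m)\leq2\ell(C_i)-m\,\ell(E_i).
\end{equation*}
The claim now follows by the second part of Theorem~\ref{thm:min}.
\end{proof}

We can now show that obstructions are not lost in ultraproducts.

\begin{theorem}\label{thm:lift}
Suppose $K$ is algebraically closed, and is existentially closed in an
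ultraproduct of admissible GVFs $K_i$.  Let $F$ be a GVF that is a
finitely generated extension of $K$, let $\vec c_0$, \dots, $\vec c_r$
be tuples in $F$, and let $\epsilon>0$.  When $F$ is spread out, then for
almost all $i$, the field $F_i$ can be made into a GVF extending $K_i$ in
which, for each $s$,
\begin{equation*}
|h(\vec c_{si})-h(\vec c_s)|\leq\epsilon.
\end{equation*}
\end{theorem}

\begin{proof}
By scaling the tuples and adding another, we may assume that each has
$1$ as its first entry, and that $F=K(\vec c_0)$.  Let
$\gamma_s=h(\vec c_s)$.  Suppose the claim fails.  Then for almost all
$i$, Theorem~\ref{thm:dual} gives an obstruction over $K_i$, with
coefficients $\theta_{si}$.  Since $[\vec c_{0i}]\geq0$, we can increase
$\theta_{0i}$ a little and still have an obstruction.  So we may assume
that the $\theta_{si}$ are not all $0$, and then, by scaling, that
$\sum_s|\theta_{si}|=1$.

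Let $\theta_s$ be a rational number slightly greater than
$\lim\theta_{si}$.  Since $[\vec c_{si}]\geq0$, we have, for almost all
$i$,
\begin{align*}
\frac1{k_i}[f_i]+E_i&\leq\sum_s\theta_s[\vec c_{si}],&
\ell(E_i)&>\sum_s\theta_s\gamma_s+\frac\epsilon2.
\end{align*}
Here we have no control of $f_i$, $k_i$, or $E_i$.  Let $M$ be a common
denominator of the $\theta_s$, and let $\delta=M\epsilon/2$.  There are
tensor products $\vec a$ and $\vec b$ of the $\vec c_s$, each having
$\vec c_0$ as a factor, such that
\begin{equation*}
[\vec a]-[\vec b]=M\sum_s\theta_s[\vec c_s],
\end{equation*}
and likewise for the components.  Then $a_0=1$ and $F=K(\vec a)$, and
\begin{align*}
[f_i{}^M]+k_i[\vec b_i]+k_iME_i&\leq k_i[\vec a_i],&
\ell(ME_i)&>h(\vec a)-h(\vec b)+\delta.
\end{align*}

Choose a frame for $\vec a$, with constants $c$ and $C$, and spread it
out.  By Theorem~\ref{thm:bound}, for each $m$ and almost all $i$,
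\begin{equation*}
\lambda_{m+1+c}(\vec b_i{}^m)
\leq2\ell(C_i)-m\bigl(h(\vec a)-h(\vec b)+\delta\bigr).
\end{equation*}
By the two parts of Theorem~\ref{thm:min} then,
\begin{equation*}
m\,h(\vec b)\leq(m+1+c)h(\vec a)+2\ell(C)
-m\bigl(h(\vec a)-h(\vec b)+\delta\bigr).
\end{equation*}
That is, $m\delta\leq(1+c)h(\vec a)+2\ell(C)$ for all $m$; and this is
absurd.
\end{proof}

For the existentially closed GVFs of positive characteristic, nothing
more is needed.  In characteristic zero, we still have to know that such
fields are admissible.  The last theorem itself supplies this.

\begin{theorem}\label{thm:embed}
Every GVF of characteristic zero embeds in an ultraproduct of
algebraically closed GVFs of positive characteristic.  Hence every
existentially closed GVF is admissible.
\end{theorem}

\begin{proof}
Let $L$ be a GVF of characteristic zero; we may assume it is
algebraically closed.  In our sense, the fields $\Q\alg$ and
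$\F_p{}\alg$ have only the trivial absolute value, so each is a GVF in
just one way, with all heights $0$.  The first embeds in a non-principal
ultraproduct of the others, and by the Nullstellensatz it is
existentially closed there.

Let $B$ be a finite subset of $L$ that contains $0$ and $1$, and let
$\epsilon>0$.  We apply Theorem~\ref{thm:lift} to the extension
$\Q\alg(B)$ of $\Q\alg$.  We obtain a GVF of positive characteristic,
which we may take to be algebraically closed, and an injective map of
$B$ into it.  This map preserves $0$, $1$, and those sums and products
that lie in $B$; and it changes the heights of tuples from $B$ by at
most $\epsilon$.  The pairs $(B,\epsilon)$ form a directed set.  With
respect to an ultrafilter containing its final segments, our maps
combine to give an embedding of $L$ in the ultraproduct.
\end{proof}

We have now reached the result promised at the beginning.

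\begin{theorem}\label{thm:main}
Every ultraproduct of existentially closed GVFs is existentially closed.
Therefore $\GVF$ has a model-companion.
\end{theorem}

\begin{proof}
Let $K$ be the ultraproduct of existentially closed GVFs $K_i$.  These
are admissible, by Theorem~\ref{thm:embed}; and $K$ is algebraically
closed, and is trivially existentially closed in itself.  Suppose a
finite system of equations and inequations over $K$ has a solution
$\vec b$ in some GVF that extends $K$.  Let $\vec c_0=(1,\vec b)$, let
$\vec c_1$, \dots, $\vec c_r$ be the values at $\vec b$ of given tuples
of polynomials, and let $\epsilon>0$.  We spread out $K(\vec b)$.

For almost all $i$, the component $\vec b_i$ solves the corresponding
system over $K_i$.  By Theorem~\ref{thm:lift}, it does so in a GVF that
extends $K_i$, in which each $h(\vec c_{si})$ is within $\epsilon$ of
$h(\vec c_s)$.  Since $K_i$ is existentially closed, there is a solution
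$\vec b'_i$ in $K_i$ itself, with $2\epsilon$ in place of $\epsilon$.  In
particular, the heights $h(1,\vec b'_i)$ are bounded.  So the
$\vec b'_i$ are the components of a solution in $K$, and its heights are
within $2\epsilon$ of the desired ones.
\end{proof}

The foregoing argument does not reach number fields.  There
$h(1,2)>0$, while this height is $0$ in every ultraproduct of GVFs of
positive characteristic; so Theorem~\ref{thm:embed} has no counterpart.

Finally, we can identify the completions of the model-companion.  Here
alone do we use the theorem of \cite{BH} that $\Bbbk(t)\alg$ is
existentially closed for every field $\Bbbk$.

\begin{theorem}
Existentially closed GVFs of the same characteristic are elementarily
equivalent.  Hence the theory of the GVF $\Bbbk(t)\alg$ is
model-complete and depends only on the characteristic of $\Bbbk$; and
every non-principal ultraproduct of the $\F_p(t)\alg$, over the primes
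$p$, is elementarily equivalent to $\mathbb C(t)\alg$.
\end{theorem}

\begin{proof}
Let $K$ and $L$ be existentially closed, of the same characteristic, and
embed in each of them the algebraic closure $\Bbbk_0$ of the prime field.
Let $F_0$ be a subfield of $L$ that is finitely generated over $\Bbbk_0$.
Then $K\otimes_{\Bbbk_0}F_0$ is a normal Noetherian domain; let $F$ be
its field of fractions.  We show that, in $F$, there is no obstruction to
giving finitely many tuples from $F_0$ the heights that they have in
$L$.  For this it is enough to show that, if
\begin{equation}\label{eqn:jep}
\frac1k[f]+E\leq D,
\end{equation}
where $E\in\Div(K)$ and $D\in\Div(F_0)$, then $\ell(E)\leq0\leq\ell(D)$.

The absolute values that come from the primes of height one of
$K\otimes_{\Bbbk_0}F_0$ are trivial on $K$ and on $F_0$.  By
\eqref{eqn:jep} then, $f$ belongs to this ring.  So
$f=\sum_je_j\otimes f_j$, where each of $\vec e$ and $\vec f$ is linearly
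independent over $\Bbbk_0$.  Every $v$ in $V(K)$ extends to an absolute
value $w$ of $F$ that is trivial on $F_0$, and for which
$|f|_w=\max_j|e_j|_v$.  Indeed, the norm given by this rule is
multiplicative, because the tensor product of $F_0$ with the residue
field of $v$ is a domain.  Thus \eqref{eqn:jep} yields
$[\vec e]/k+E\leq0$, and so $\ell(E)\leq0$.  By symmetry it yields
$[\vec f]/k\leq D$, and so $\ell(D)\geq0$.

By Theorem~\ref{thm:dual}, every finite part of $L$ can now be realized,
with heights as nearly right as we like, in an extension of $K$, and
hence in $K$ itself.  So $L$ embeds in an ultrapower of $K$.  By
Theorem~\ref{thm:main}, the embedding is elementary.  The remaining
claims follow, since the fields named in them are all existentially
closed.
\end{proof}

\end{document}
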